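\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,url,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\pr}{pr}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbP}{\mathbb{P}}

\begin{document}

\title{Uniqueness of infinite periodicities of hyperbolic links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Mostow rigidity to the regular covers of finite-volume hyperbolic 3-manifolds whose fundamental groups are not finitely generated:
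a homeomorphism between such covers is homotopic to an isometry whenever it is a quasi-isometry.
Consequently, a hyperbolic link in the 3-torus, the thickened torus, or any non-Seifert aspherical 3-manifold is determined by the bounded isotopy class of its preimage in the universal cover.
For infinite cyclic covers no metric hypothesis is needed, and we deduce that a non-fibered hyperbolic knot in $S^{3}$ is determined up to mirror image by the commutator subgroup of its group.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:intro}

A link in a 3-manifold $X$ has a preimage in the universal cover $\widetilde{X}$, on which $\pi_{1}(X)$ acts as a group of periodicities.
One would like to know whether the link can be recovered from its preimage after this action is forgotten.
Sakuma~\cite{Sakuma86} and Boileau and Flapan~\cite{BF87} established uniqueness of the free periodicities of each order for prime knots in $S^{3}$.
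Yoshida~\cite{Yoshida25} proved that every link in $\bbR\bbP^{3}$ is determined by its preimage in $S^{3}$.
The analogous statement for $L(4,1)$ is false \cite{Manfredi14, Yoshida24}.

If $\pi_{1}(X)$ is infinite, the preimage is a non-compact tangle.
The basic examples are the periodic tangles, which cover links in $S^{1} \times D^{2}$, $T^{2} \times I$, and $T^{3}$.
For these three manifolds, Kotorii, Mahmoudi, Matsumoto, and Yoshida~\cite{KMMY25} proved that a link is determined by its preimage in any finite cover.
This concerns the isotopies of $\widetilde{X}$ that retain a finite-index group of periods.
The hyperbolic case of these uniqueness results rests on Mostow rigidity.
That theorem says nothing about an isotopy that retains no periods, since the complement of the tangle has infinite volume.

Our purpose is to treat such isotopies.
All 3-manifolds are connected and orientable, links are non-empty, and links and isotopies are smooth.
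A compact 3-manifold is \emph{hyperbolic} if its interior has a complete hyperbolic metric of finite volume, and a link is \emph{hyperbolic} if its exterior is.
A cover of a compact manifold is given the distance induced by a lifted Riemannian metric.
Two subsets of $\widetilde{X}$ are \emph{boundedly isotopic} if one is carried to the other by an ambient isotopy $(h_{s})_{0 \leq s \leq 1}$ with $\sup_{x} d(x, h_{1}(x)) < \infty$.
We require no equivariance and no bound on the local distortion.

\begin{thm}
\label{thm:link}
Let $X$ be a compact irreducible 3-manifold whose fundamental group is infinite and not cyclic.
Assume that
\begin{equation}
\text{every element of $\pi_{1}(X)$ with finitely many conjugates is central.} \tag{$*$}
\end{equation}
Let $L_{0}$ be a hyperbolic link in $X$, and let $L_{1}$ be any link in $X$.
If their preimages in $\widetilde{X}$ are boundedly isotopic, then $L_{1}$ is isotopic to $L_{0}$.
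\end{thm}

The condition $(*)$ holds for $T^{3}$ and $T^{2} \times I$.
By the Seifert fiber space theorem \cite{CJ94, Gabai92}, it also holds whenever $X$ is not Seifert fibered.
An isotopy of a finite cover lifts to a bounded isotopy, and so $L_{0}$ is in particular determined by its preimage in any finite cover.
The theorem becomes false if we omit boundedness, hyperbolicity, or $(*)$, or if we allow the solid torus (Remark~\ref{rem:sharp}).

Theorem~\ref{thm:link} comes from the following rigidity theorem, in which the deck group is arbitrary.

\begin{thm}
\label{thm:rigid}
Let $Y$ be a regular cover of a compact hyperbolic 3-manifold $M$ such that $\pi_{1}(Y)$ is not finitely generated.
Let $Y'$ be a regular cover of a compact 3-manifold $M'$.
Suppose that a homeomorphism $h \colon Y' \to Y$ is a quasi-isometry.
Then $M'$ is hyperbolic, $M$ and $M'$ have a common finite cover, and the restriction of $h$ to the interiors is homotopic to an isometry of the complete hyperbolic metrics.
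\end{thm}

The hypothesis on $h$ concerns only the large-scale geometry of the deck groups.
A priori, $h$ may send loops of bounded length to homotopy classes of unbounded length.
The excluded covers are the finite covers, where Mostow rigidity applies, and the universal cover and the covers given by virtual fibers, for which the statement fails in general.

For infinite cyclic covers, an abstract isomorphism of fundamental groups suffices.

\begin{thm}
\label{thm:cyclic}
Let $M$ be a compact hyperbolic 3-manifold, and let $N$ be the kernel of an epimorphism $\pi_{1}(M) \to \bbZ$ that is not induced by a fibration.
Then every automorphism of $N$ is induced by an isometry of $\bbH^{3}/N$.
If $M'$ is a compact irreducible 3-manifold and an epimorphism $\pi_{1}(M') \to \bbZ$ has kernel isomorphic to $N$, then $M'$ is hyperbolic, and $M$ and $M'$ have a common finite cyclic cover.
\end{thm}

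\begin{thm}
\label{thm:knot}
Let $K$ be a non-fibered hyperbolic knot in $S^{3}$, and let $K'$ be any knot in $S^{3}$.
If the commutator subgroups of their groups are isomorphic, then $K'$ is isotopic to $K$ or its mirror image.
\end{thm}

In particular, the infinite cyclic cover determines such a knot.
By contrast, the commutator subgroup for a fibered knot of genus $g$ is free of rank $2g$, and so it records only the genus.

The closest earlier rigidity result that we know is due to Brock, Minsky, Namazi, and Souto~\cite{BMNS16}.
They proved uniqueness of the hyperbolic metric on infinite gluings of compact pieces whose gluing maps have bounded combinatorics and large heights.
See \cite{Cremaschi19} for the existence of hyperbolic metrics on other manifolds of infinite type.
As in \cite{BMNS16}, we use McMullen's rigidity theorem and, in the cyclic case, Thurston's relative compactness theorem.

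In Section~\ref{section:normal}, we reduce rigidity to an upper bound on translation lengths.
In Section~\ref{section:qi}, we obtain this bound from the area of geodesic triangles and prove Theorem~\ref{thm:rigid}.
There we also remove the metric hypothesis for a class of covers of closed manifolds (Theorem~\ref{thm:one-ended}).
Section~\ref{section:links} contains the proof of Theorem~\ref{thm:link}, and Section~\ref{section:cyclic} contains those of Theorems~\ref{thm:cyclic} and \ref{thm:knot}.

\section{Normal subgroups of lattices}
\label{section:normal}

In this section, we give a criterion for an automorphism of a normal subgroup of a lattice to come from an isometry.
The following notation is used throughout the paper.

Let $\Gamma < \mathrm{PSL}(2,\bbC)$ be a torsion-free lattice, and let $N$ be a normal subgroup that is not finitely generated.
The limit set of $N$ is the whole sphere, and so the centralizer of $N$ in $\Isom(\bbH^{3})$ is trivial.
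Let $\Lambda$ denote the normalizer of $N$ in $\Isom(\bbH^{3})$.
An element of $\Lambda$ near the identity commutes with two given loxodromic elements of $N$ with distinct axes, and so it is trivial.
Hence $\Lambda$ is discrete and contains $\Gamma$ with finite index.
We put $Q = \Gamma/N$ and $G = \Lambda/N$.
For $\gamma \in \Lambda$, let $c_{\gamma} \in \Aut(N)$ denote the conjugation $g \mapsto \gamma g \gamma^{-1}$.
We call these automorphisms \emph{geometric}.
The translation length of an isometry $g$ is denoted by $\ell(g)$.

Choose a $\Lambda$-invariant family of disjoint closed horoballs centered at the parabolic fixed points of $\Gamma$, and let $\Omega$ be the complement of their interiors.
If $\Gamma$ is cocompact, then $\Omega = \bbH^{3}$.
We put $M = \Omega/\Gamma$ and $Y = \Omega/N$, and give $Y$ its path metric.
The groups $Q$ and $G$ act properly, cocompactly, and isometrically on $Y$.
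Let $p \colon \bbH^{3} \to \bbH^{3}/N$ be the projection.

The tameness theorem \cite{Agol04, CG06} and the covering theorem \cite{Canary96} give the following dichotomy.

\begin{thm}
\label{thm:tame}
Let $H < \Gamma$ be finitely generated.
Either $H$ is geometrically finite, or there are finite-index subgroups $H_{0} < H$ and $\Gamma_{0} < \Gamma$ such that $H_{0}$ is normal in $\Gamma_{0}$ and $\Gamma_{0}/H_{0} \cong \bbZ$.
\end{thm}

If $H < N$, the second alternative would make $N \cap \Gamma_{0}$, and hence $N$, finitely generated.
Thus every finitely generated subgroup of $N$ is geometrically finite.

For $Z \subset \Omega$, let $Z^{*}$ denote the closed convex hull of the union of $Z$ and the geodesic rays from the points of $Z \cap \partial\Omega$ to the centers of their horoballs.

\begin{lem}
\label{lem:hull}
For each $R$ there is $R'$ with the following property.
If $Z \subset \Omega$ is path connected and $\diam p(Z) \leq R$, then $\diam p(Z^{*} \cap \Omega) \leq R'$.
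\end{lem}
\begin{proof}
After applying an element of $\Gamma$, we may assume that $Z$ lies in a fixed component $\widetilde{B}$ of $p^{-1}(B)$, where $B \subset Y$ is a compact connected submanifold depending only on $R$.
The stabilizer $H$ of $\widetilde{B}$ in $N$ is finitely generated and acts cocompactly on $\widetilde{B}$.
We take $B$ so large that $H$ is non-elementary.
Let $C_{r}$ be the closed $r$-neighborhood of the convex hull of the limit set of $H$, and choose $r$ with $\widetilde{B} \subset C_{r}$.

The union of the convex set $C_{r}$ and any family of rays starting in it is quasiconvex with a universal constant.
Hence $Z^{*}$ lies within a universal distance $s$ of the union of $C_{r}$ and the rays that define $Z^{*}$.
A point of such a ray within distance $s$ of $\Omega$ is within distance $s$ of the initial point.
Therefore $Z^{*} \cap \Omega \subset C_{r+2s} \cap \Omega$.
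Since $H$ is geometrically finite, its convex core is the union of a compact set and finitely many cusp regions, which may be taken arbitrarily deep in the horoballs.
Hence $(C_{r+2s} \cap \Omega)/H$ is compact, and so is its image in $Y$.
\end{proof}

Suppose that a loop $\kappa$ in $Y$ represents a loxodromic element, and let $\kappa^{*}$ be the homotopic closed geodesic in $\bbH^{3}/N$.
The axis lies in the closed convex hull of a lift of $\kappa$, and it is not contained in a horoball.
Hence $\kappa^{*} \cap Y$ is non-empty, and it lies within distance $R'$ of $\kappa$ if $\diam \kappa \leq R$.

We need two known rigidity theorems.
The second extends work of Sullivan~\cite{Sullivan81}.

\begin{thm}
\label{thm:known}
\begin{enumerate}
\item \textup{(Schwartz \cite{Schwartz95})}
If $\Gamma$ is not cocompact and $f \colon \Gamma \to \Gamma$ is a quasi-isometry, there is $\iota \in \Isom(\bbH^{3})$ such that $\sup_{\gamma} d(f(\gamma)o, \iota\gamma o) < \infty$ for $o \in \bbH^{3}$.
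\item \textup{(McMullen \cite[Theorem 2.9]{McMullen96})}
If the injectivity radius of a complete hyperbolic 3-manifold is bounded above on its convex core, then its limit set supports no invariant measurable line field.
\end{enumerate}
\end{thm}

\begin{prop}
\label{prop:criterion}
Let $\varphi \in \Aut(N)$.
Suppose that
\[
\sup_{\gamma \in \Gamma} \ell(\varphi(\gamma g \gamma^{-1})) < \infty
\quad \text{and} \quad
\sup_{\gamma \in \Gamma} \ell(\varphi^{-1}(\gamma g \gamma^{-1})) < \infty
\]
for each loxodromic $g \in N$.
Then $\varphi$ is geometric.
\end{prop}
\begin{proof}
Put $\varphi_{\gamma} = \varphi \circ c_{\gamma}$.
We first show that $|\tr \varphi_{\gamma}(g)|$ is bounded in $\gamma$ for every $g \in N$.
For loxodromic $g$, this is the hypothesis.
In general, take a loxodromic $x \in N$.
Since $\Gamma$ is discrete and torsion-free, $g$ does not send one fixed point of $x$ to the other.
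Hence both diagonal entries of $g$ are non-zero in a basis that diagonalizes $x$.
After $x$ is replaced with a high power, $gx^{\pm 1}$ and $gx^{\pm 2}$ are loxodromic.
The bound then follows by applying the identity
\[
2 \tr g = (\tr x)(\tr gx + \tr gx^{-1}) - (\tr gx^{2} + \tr gx^{-2})
\]
of $\mathrm{SL}(2,\bbC)$ to lifts of $\varphi_{\gamma}(g)$ and $\varphi_{\gamma}(x)$.

Let $S \subset N$ be a finite set containing two non-commuting elements.
We claim that the tuples $(\varphi_{\gamma}(s))_{s \in S}$ fall into finitely many $\Gamma$-conjugacy classes.
Lift each tuple to $\mathrm{SL}(2,\bbC)$, and conjugate it there so that its Euclidean norm is at most twice the infimum over its conjugates.
If these norms are unbounded, a subsequence of the rescaled tuples converges to a tuple of norm $1$ in which every positive word has trace zero.
Every such word is then nilpotent, and so the matrices are strictly upper triangular in a common basis.
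Thus some conjugate of the limit has norm less than $1/2$, which contradicts our choice.
Hence there are a constant $D$ and points $x_{\gamma} \in \bbH^{3}$ that are moved at most $D$ by all the $\varphi_{\gamma}(s)$.
If $x_{\gamma}$ had depth greater than $D$ in a horoball, these elements would preserve the horoball and commute.
Thus $x_{\gamma}$ lies in the closed $D$-neighborhood of $\Omega$.
The claim follows because $\Gamma$ acts properly and cocompactly on this neighborhood.

Fix non-commuting $a, b \in N$.
Their common centralizer in $\Gamma$ is trivial.
By the claim, there is a map $f \colon \Gamma \to \Gamma$ such that the automorphisms
\[
\psi_{\gamma} = c_{f(\gamma)}^{-1} \circ \varphi \circ c_{\gamma}
\]
send $(a,b)$ into a finite set.
By choosing $f$ first on coset representatives, we arrange that $f(\nu\gamma) = \varphi(\nu) f(\gamma)$ for $\nu \in N$.
Call a family of automorphisms \emph{pointwise finite} if each element of $N$ has finitely many images under it.
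The claim for $S = \{a,b,g\}$ and the triviality of the centralizer show that $\{\psi_{\gamma}\}$ is pointwise finite.
Composites of two pointwise finite families form a pointwise finite family.
Moreover, if $\{\beta_{j}\}$ and $\{c_{t_{j}} \circ \beta_{j}\}$ are pointwise finite with $t_{j} \in \Gamma$, then evaluation on $(a,b)$ shows that $\{t_{j}\}$ is finite.

Construct $f'$ and $\psi'_{\gamma}$ from $\varphi^{-1}$ in the same way.
For a generator $s$ of $\Gamma$, we have
\[
\psi_{\gamma s} = c_{f(\gamma s)^{-1} f(\gamma)} \circ \psi_{\gamma} \circ c_{s},
\qquad
\psi'_{f(\gamma)} \circ \psi_{\gamma} = c_{f'(f(\gamma))^{-1}\gamma}.
\]
The first equality shows that $f$ is Lipschitz for a word metric, and the second shows that $f' \circ f$ is at bounded distance from the identity.
By symmetry, $f$ is a quasi-isometry with quasi-inverse $f'$.

Suppose that $\Gamma$ is not cocompact, and take $\iota$ as in Theorem~\ref{thm:known}(1).
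For $\nu \in N$, the distance between $\varphi(\nu)\iota\gamma o$ and $\iota\nu\gamma o$ is bounded in $\gamma$.
Hence $\varphi(\nu)\iota$ and $\iota\nu$ agree on the sphere at infinity, and $\varphi = c_{\iota}$.

Suppose that $\Gamma$ is cocompact.
Then $f$ extends to a quasiconformal homeomorphism of the sphere, possibly reversing the orientation, which conjugates each $\nu \in N$ to $\varphi(\nu)$.
Its directions of maximal stretch form an $N$-invariant measurable line field.
The injectivity radius of $\bbH^{3}/N$ is bounded above, since $Q$ acts cocompactly and $N$ is non-trivial.
By Theorem~\ref{thm:known}(2), the homeomorphism is $1$-quasiconformal.
Hence it is the extension of an isometry $\iota$, and $\varphi = c_{\iota}$.
\end{proof}

We also record a standard fact.

\begin{lem}
\label{lem:holonomy}
Let $M'$ be a compact irreducible 3-manifold, and let $\rho \colon \pi_{1}(M') \to \Lambda$ be injective with image of finite index.
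Then $M'$ is hyperbolic with holonomy $\rho$.
In particular, the image of $\rho$ preserves the orientation.
\end{lem}
\begin{proof}
A lattice is non-cyclic and freely indecomposable, and so $\partial M'$ is incompressible.
The finite cover of $M'$ corresponding to $\rho^{-1}(\Gamma)$ is homotopy equivalent to a finite cover of $M$.
These covers are homeomorphic by \cite{Johannson79} if they have boundary, and by \cite{GMT03} if they are closed.
Hence $M'$ is hyperbolic by geometrization, and the Mostow--Prasad theorem identifies its holonomy with $\rho$.
\end{proof}

\section{Homeomorphisms that are quasi-isometries}
\label{section:qi}

We now prove Theorem~\ref{thm:rigid}.
We straighten a map in the manner of Gromov and Thurston.
The straightened triangles may be very long, but each has area at most $\pi$, as in Cooper's volume estimate \cite{Cooper99}.
Therefore a generic short loop in the target meets them a bounded number of times, and its preimage is short.
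In this way a map gives length bounds for the inverse of the automorphism that it induces.

\begin{prop}
\label{prop:area}
Let $u \colon (Y, \partial Y) \to (Y, \partial Y)$ be a continuous quasi-isometry of non-zero degree that induces $\varphi \in \Aut(N)$.
Then $\sup_{\gamma \in \Gamma} \ell(\varphi^{-1}(\gamma g \gamma^{-1})) < \infty$ for each non-trivial $g \in N$.
\end{prop}
\begin{proof}
Lift a smooth triangulation of $M$ to $Y$ and $\Omega$, and let $\tilde{u} \colon \Omega \to \Omega$ be a $\varphi$-equivariant lift of $u$.
Using the hyperboloid model, send the point with barycentric coordinates $(t_{i})$ in a simplex with vertices $x_{i}$ to the normalization of $\sum t_{i} \tilde{u}(x_{i})$.
This defines a $\varphi$-equivariant map $\Omega \to \bbH^{3}$, which descends to a map $v \colon Y \to \bbH^{3}/N$ that is smooth on each simplex.
On a triangle, a lift of $v$ either parametrizes a geodesic triangle or has image in a geodesic.
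Hence $v$ has area at most $\pi$ on each triangle, counted with multiplicity.

Consider the geodesic homotopy from $u$ to $v$.
The track of a simplex $\sigma$ lies in $p(\tilde{u}(\tilde{\sigma})^{*})$, where $\tilde{\sigma}$ is a lift of $\sigma$.
The sets $u(\sigma)$ have uniformly bounded diameter.
By Lemma~\ref{lem:hull}, the part of the track in $Y$ lies within a uniform distance of $u(\sigma)$.
Since $u$ is a quasi-isometry, for each compact $U \subset Y$ there is a number $n$ such that every translate $qU$ with $q \in Q$ meets the tracks of at most $n$ simplices.
If $\sigma \subset \partial Y$, its track misses $\Int Y$ because horoballs are convex.
Thus the homotopy is proper over $\Int Y$ and keeps the image of $\partial Y$ outside $\Int Y$.
Consequently, $v$ has the same degree over $\Int Y$ as $u$.

Take a smooth solid torus $U = S^{1} \times D^{2}$ in $\Int Y$ whose core represents $g$, where $D^{2}$ is the unit disk.
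Let $\gamma \in \Gamma$ have image $q \in Q$.
The core of $qU$ represents $\gamma g \gamma^{-1}$.
The derivative of the projection $\pr \colon qU \to D^{2}$ has norm at most a constant $C$ independent of $q$.
For $z \in D^{2}$, let $m(z)$ be the number of points of the 2-skeleton of $Y$ that $v$ maps to the circle $\kappa_{z} = \pr^{-1}(z)$.
The area formula gives
\[
\int_{D^{2}} m(z) \, dz \leq n \pi C^{2}.
\]
By this inequality and Sard's theorem, there is $z \in \Int D^{2}$ with $m(z) \leq 2nC^{2}$ that is a regular value of $\pr \circ v$ on every simplex of every dimension.

The set $v^{-1}(\kappa_{z})$ is then a closed piecewise smooth 1-manifold that misses the edges and crosses the triangles transversely.
We orient it using the orientations of $Y$ and $D^{2}$.
Counting the preimages of a generic point of $\kappa_{z}$ with signs, we see that the total degree of $v^{-1}(\kappa_{z}) \to \kappa_{z}$ is the degree of $v$.
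Hence some component $\beta$ maps to $\kappa_{z}$ with degree $e \neq 0$.
Since $v$ induces $\varphi$, the loop $\beta$ represents the conjugacy class of $\varphi^{-1}(\gamma g \gamma^{-1})^{e}$.
The triangles cut $\beta$ into at most $2nC^{2}$ arcs, each in a tetrahedron.
If $D$ bounds the intrinsic diameters of the tetrahedra, $\beta$ is homotopic to a loop of length at most $2nC^{2}D$.
Therefore $\ell(\varphi^{-1}(\gamma g \gamma^{-1})) \leq 2nC^{2}D$, and this bound does not depend on $\gamma$.
\end{proof}

Applying Proposition~\ref{prop:area} to a homeomorphism and its inverse, and then using Proposition~\ref{prop:criterion}, we obtain the following.

\begin{cor}
\label{cor:self}
If a self-homeomorphism of $Y$ is a quasi-isometry, the automorphisms of $N$ induced by its lifts are geometric.
\end{cor}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Let $Q'$ be the deck group of $Y' \to M'$.
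We identify $\pi_{1}(M')$ with the group $\Gamma'$ of all lifts to $\Omega$ of the homeomorphisms $hqh^{-1}$ for $q \in Q'$.
It contains $N$ as a normal subgroup with quotient $Q'$.
By Corollary~\ref{cor:self}, each $\gamma \in \Gamma'$ acts on $N$ as a unique element $\rho(\gamma) \in \Lambda$.
The homomorphism $\rho \colon \Gamma' \to \Lambda$ is the identity on $N$.
It induces a homomorphism $\bar{\rho} \colon Q' \to G$ such that $\bar{\rho}(q)$ is homotopic to $hqh^{-1}$.

Take a closed geodesic $\kappa^{*}$ in $\bbH^{3}/N$, a point $y \in \kappa^{*} \cap Y$, and a loop $\kappa$ in $Y$ through $y$ that is homotopic to $\kappa^{*}$.
The loops $hqh^{-1}(\kappa)$ have uniformly bounded diameter, and their geodesic representatives are $\bar{\rho}(q)\kappa^{*}$.
By the observation after Lemma~\ref{lem:hull},
\begin{equation}
\label{eq:close}
\sup_{q \in Q'} d(\bar{\rho}(q)y, \, hqh^{-1}(y)) < \infty.
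\end{equation}
Since $Q'$ acts properly and cocompactly on $Y'$ and $h$ is a quasi-isometry, it follows that $\bar{\rho}$ has finite kernel and that the orbit $\bar{\rho}(Q')y$ is coarsely dense in $Y$.
Hence $\bar{\rho}(Q')$ has finite index in $G$.

The kernel of $\rho$ injects into that of $\bar{\rho}$.
Since $M'$ is covered by $\Omega$, it is irreducible and $\Gamma'$ is torsion-free.
Thus $\rho$ is injective, and $M'$ is hyperbolic with holonomy $\rho$ by Lemma~\ref{lem:holonomy}.
The resulting isometry $\Int Y' \to \bbH^{3}/N$ induces the same isomorphism of fundamental groups as $h$, and so it is homotopic to $h$.
The group $\Gamma \cap \rho(\Gamma')$ gives a common finite cover.
\end{proof}

Sometimes the quasi-isometry can be produced from the group alone.
The next theorem applies, for example, when $Y$ is exhausted by compact submanifolds bounded by incompressible surfaces.

\begin{thm}
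\label{thm:one-ended}
Let $N$ be a normal subgroup of a torsion-free cocompact lattice $\Gamma < \mathrm{PSL}(2,\bbC)$.
If $N$ is a strictly increasing union of finitely generated one-ended groups, then every automorphism of $N$ is geometric.
\end{thm}
\begin{proof}
Let $\varphi \in \Aut(N)$.
For a non-trivial subgroup $H < N$, let $C(H)$ denote the convex hull of its limit set.
If $H$ is finitely generated, then $p(C(\varphi(\gamma H \gamma^{-1})))$ has diameter bounded independently of $\gamma \in \Gamma$.
To see this, enlarge $H$ so that it is one-ended.
Every finitely generated subgroup of $N$ is convex cocompact, and hence finitely presented.
By Delzant~\cite{Delzant95}, a word-hyperbolic group has only finitely many conjugacy classes of subgroups isomorphic to a given finitely presented one-ended group.
Thus the sets in question are $Q$-translates of finitely many compact sets.

Lift a triangulation of $M$ to $\bbH^{3}$, choose representatives $x_{i}$ of the $\Gamma$-orbits of vertices, and fix a non-trivial $g \in N$.
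Choose $\varphi$-equivariantly a point $\tilde{u}(\gamma x_{i})$ on the axis of $\varphi(\gamma g \gamma^{-1})$, and extend $\tilde{u}$ by straight simplices.
There is a group $H$, generated by finitely many conjugates of $g$, such that every simplex is mapped into some $C(\varphi(\gamma H \gamma^{-1}))$.
Hence the induced map $u \colon Y \to Y$ is coarsely Lipschitz.
Construct $\tilde{u}'$ and $u'$ from $\varphi^{-1}$ in the same way.

The map $w = \tilde{u}' \circ \tilde{u}$ commutes with $N$.
Let $Z$ be a closed metric neighborhood of the axis of $g$ with $\Gamma Z = \bbH^{3}$.
The sets $\gamma Z$ and $w(\gamma Z)$ have images of uniformly bounded diameter in $Y$, and the closed convex hull of each contains the axis of $\gamma g \gamma^{-1}$.
Apply Lemma~\ref{lem:hull} first to $w(\gamma Z)$ and then to $\gamma Z \cup w(\gamma Z)^{*}$.
We find that the geodesic homotopy from $u' \circ u$ to the identity has tracks of uniformly bounded diameter.
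The same holds for $u \circ u'$.
Hence $u$ and $u'$ are quasi-isometries of degree $\pm 1$, and Propositions~\ref{prop:area} and \ref{prop:criterion} apply.
\end{proof}

\section{Links in aspherical 3-manifolds}
\label{section:links}

In this section, we apply Theorem~\ref{thm:rigid} to link exteriors.
As in \cite{KMMY25, Yoshida25}, we compare two actions of the deck group inside one group of isometries.
Here that group is infinite.

We form the exterior of a link by replacing the link with its unit normal bundle.
A diffeomorphism of pairs then induces a diffeomorphism of exteriors that preserves the meridians.
Let $L$ be a hyperbolic link in a compact 3-manifold $X$, let $M$ be its exterior, and let $Y$ be the exterior of its preimage $\widetilde{L} \subset \widetilde{X}$.
Then $Y \to M$ is a regular cover with deck group $Q = \pi_{1}(X)$, and the natural map $Y \to \widetilde{X}$ is an equivariant quasi-isometry.
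The group $N = \pi_{1}(Y)$ contains the meridians, and so its limit set is the whole sphere.
If it is finitely generated, Theorem~\ref{thm:tame} shows that $Q$ is finite or virtually $\bbZ$.
In all other cases, we are in the setting of Section~\ref{section:normal}.

We will use the fact that two essential loops in $\partial Y$ that are homotopic in $Y$ are homotopic in $\partial Y$.
For example, it shows that the isometry in Theorem~\ref{thm:rigid} preserves the meridians if $h$ does.
Filling the common finite cover along the meridians, we obtain an analogue of Bieberbach's theorem for tangles.

\begin{cor}
\label{cor:bieberbach}
Let $L \subset X$ and $L' \subset X'$ be links in compact 3-manifolds, where $L$ is hyperbolic and $\pi_{1}(X)$ is neither finite nor virtually $\bbZ$.
If a diffeomorphism $(\widetilde{X'}, \widetilde{L'}) \to (\widetilde{X}, \widetilde{L})$ is a quasi-isometry, then $(X,L)$ and $(X',L')$ have diffeomorphic finite covers.
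\end{cor}

From now on, let $X$ and $L = L_{0}$ be as in Theorem~\ref{thm:link}.
Then $\widetilde{X}$ is contractible and $Q$ is torsion-free.
Since $Q$ is not cyclic, it is not virtually cyclic.
Let $G_{0} < G$ consist of the elements that preserve the orientation and permute the free homotopy classes of meridians in $Y$.
It contains $Q$ with finite index.
Let $\Delta$ be the normal subgroup of $G_{0}$ formed by the elements with finitely many conjugates.

\begin{lem}
\label{lem:central}
The group $\Delta$ is torsion-free, and each of its elements commutes with $Q$.
\end{lem}
\begin{proof}
Foliate the components of $\partial Y$ around $\widetilde{L}$ by the meridians that are Euclidean geodesics, and fill each leaf with a disk.
The result is a copy of $\widetilde{X}$, to which the action of $G_{0}$ extends smoothly.
Suppose that $\delta \in \Delta$ has prime order $r$.
By Smith theory, its fixed set in $\widetilde{X}$ is non-empty and $\bbZ/r\bbZ$-acyclic.
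Since $\delta$ preserves the orientation, this set is a 1-manifold, and so it is an interval.
The centralizer of $\delta$ in $Q$ acts freely and properly on this interval, and so it is cyclic.
This is impossible because it has finite index in $Q$.

Thus $\Delta$ is torsion-free.
A torsion-free group whose conjugacy classes are finite is abelian \cite{Neumann51}.
For $\delta \in \Delta$, some positive power $\delta^{n}$ lies in $Q$, and it is central in $Q$ by $(*)$.
Hence $(q\delta q^{-1})^{n} = \delta^{n}$ for $q \in Q$, which gives $q\delta q^{-1} = \delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:link}]
The isotopy provides an orientation-preserving diffeomorphism $h$ of $\widetilde{X}$ with bounded displacement such that $h(\widetilde{L_{1}}) = \widetilde{L_{0}}$.
Let $M'$ and $Y'$ be the exteriors of $L_{1}$ and $\widetilde{L_{1}}$.
The induced map $h \colon Y' \to Y$ is a quasi-isometry.
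The proof of Theorem~\ref{thm:rigid} gives a holonomy $\rho \colon \pi_{1}(M') \to \Lambda$ and a homomorphism $\bar{\rho} \colon Q \to G$.
Each $\bar{\rho}(q)$ preserves the orientation and is homotopic to $hqh^{-1}$, and so it lies in $G_{0}$.

Put $\delta_{q} = q^{-1}\bar{\rho}(q)$.
Since $h$ has bounded displacement, $d(hqh^{-1}(y), qy)$ is bounded in $q$.
By \eqref{eq:close} and the properness of the action of $G$, the set $\{\delta_{q} \mid q \in Q\}$ is finite.
For $q, r \in Q$, we have
\[
\delta_{qr} = (r^{-1}\delta_{q}r)\,\delta_{r}.
\]
Hence $\delta_{q}$ has finitely many conjugates under $Q$, and so $\delta_{q} \in \Delta$.
By Lemma~\ref{lem:central}, the same formula now says that $q \mapsto \delta_{q}$ is a homomorphism to a torsion-free group.
Its image is finite, and so $\bar{\rho}(q) = q$ for all $q \in Q$.

It follows that $\rho(\pi_{1}(M')) = \Gamma$.
We obtain a diffeomorphism $f \colon M' \to M$ with a lift $\tilde{f} \colon Y' \to Y$ that is homotopic to $h$ and commutes with $Q$.
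It preserves the meridians, and so after an isotopy it gives a diffeomorphism $f \colon (X, L_{1}) \to (X, L_{0})$.
Since its lift $\tilde{f}$ to $\widetilde{X}$ commutes with $Q$, the map $f$ is homotopic to the identity, and $\tilde{f}$ has bounded displacement.

We check that $f$ preserves the orientation.
The map $w = \tilde{f}^{-1} \circ h$ has bounded displacement and is homotopic to the identity on $Y'$.
Hence it preserves each component $J$ of $\widetilde{L_{1}}$ together with its oriented meridian.
If $J$ is a circle, $w$ also preserves its oriented longitude.
If $J$ is a line, it is invariant under an element $q \in Q$ of infinite order.
As $d(q^{i}x, q^{-j}x) \to \infty$ for $i, j \to \infty$, the map $w$ cannot exchange the ends of $J$.
In both cases $w$ preserves the orientation, and so does $f$.

An orientation-preserving diffeomorphism of $X$ that is homotopic to the identity is isotopic to the identity.
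This is \cite[Theorem 7.1]{Waldhausen68} for Haken $X$, whose boundary is incompressible here since it consists of tori and $X$ is not a solid torus.
By geometrization, the remaining cases are covered by \cite{Scott85, BO91} and \cite{GMT03}.
Therefore $L_{1}$ is isotopic to $L_{0}$.
\end{proof}

\begin{rem}
\label{rem:sharp}
The following examples explain the hypotheses of Theorem~\ref{thm:link}.
\begin{enumerate}
\item Let $L_{0} \subset T^{2} \times S^{1}$ be a closed braid with pseudo-Anosov monodromy.
Its preimage is the trace of a periodic set $P \subset \bbR^{2}$ under a family $(b_{z})_{z \in \bbR}$ of diffeomorphisms with $b_{0} = \mathrm{id}$.
The isotopy $(x,z) \mapsto (b_{sz}(x), z)$ carries $P \times \bbR$, which covers a non-hyperbolic link, to $\widetilde{L_{0}}$.
Hence the metric hypotheses of Theorems~\ref{thm:link} and \ref{thm:rigid} cannot be omitted.
\item In $D^{2} \times \bbR$, the same formula gives a bounded isotopy fixed on the boundary.
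Thus all closed $n$-braids in the solid torus have boundedly isotopic preimages.
By inserting them along a homotopically non-trivial knot, we obtain non-hyperbolic counterexamples in every $X$ of Theorem~\ref{thm:link}.
\item Let $X$ be an orientable circle bundle over a closed non-orientable hyperbolic surface, and let $f$ be the half-turn in each fiber.
A lift of $f$ is boundedly isotopic to the identity.
Let $z \in \pi_{1}(X)$ be the fiber, and let $a$ project to a primitive orientation-reversing element.
Then $f_{*}(a) = za$ up to conjugacy, while the conjugates of $a^{\pm 1}$ with the same projection as $a$ are the elements $z^{2k}a$.
By \cite{Myers93}, $a$ is represented by a hyperbolic knot $L_{0}$, and $f(L_{0})$ is not isotopic to $L_{0}$.
Hence $(*)$ cannot be omitted.
\end{enumerate}
\end{rem}

\section{Infinite cyclic covers}
\label{section:cyclic}

In this section, $N$ is the kernel of an epimorphism $\chi \colon \Gamma \to \bbZ$ that is not induced by a fibration.
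It is not finitely generated by Stallings' theorem \cite{Stallings62}.
We obtain the length bounds for Proposition~\ref{prop:criterion} from the topology of long compact pieces of $Y$.

Let $W$ be a compact irreducible atoroidal 3-manifold with non-empty incompressible boundary, such that $\pi_{1}(W)$ is a non-elementary Kleinian group.
A map $(A, \partial A) \to (W, \partial W)$ of an annulus is \emph{essential} if it is $\pi_{1}$-injective and a spanning arc is not homotopic into $\partial W$ relative to its endpoints.
Each component of the characteristic submanifold $\Sigma \subset W$ \cite{JS79, Johannson79} is an $I$-bundle whose fibers are essential arcs, a solid torus, or a thickened torus.
The frontier of $\Sigma$ consists of essential annuli and boundary-parallel tori.

\begin{thm}[Thurston \cite{Thurston98}, Morgan--Shalen \cite{MS88}]
\label{thm:window}
If $g \in \pi_{1}(W)$ is represented by a loop in $W \setminus \Sigma$, then $\ell(\rho(g))$ is bounded as $\rho$ ranges over the discrete faithful representations $\pi_{1}(W) \to \mathrm{PSL}(2,\bbC)$.
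\end{thm}

This is contained in the first assertion of \cite[Theorem 0.1]{Thurston98}.
The second assertion there, which was corrected in \cite{Ohshika23}, is not needed.

Choose a properly embedded incompressible surface $F \subset M$ dual to $\chi$, without sphere or torus components, whose boundary curves are essential and coherently oriented on each torus of $\partial M$.
There is a smooth map $M \to \bbR/\bbZ$ that induces $\chi$, has $F$ as a regular level over $0$, and is a fibration on each boundary torus that meets $F$.
Let $\tau \colon Y \to \bbR$ be its lift, which is proper and Lipschitz.
Put $F_{j} = \tau^{-1}(j)$ for $j \in \bbZ$.
Each component of $\partial Y$ is a torus that misses every $F_{j}$, or an annulus $S^{1} \times \bbR$ on which $\tau$ is the projection.
By Lemma~\ref{lem:hull}, there is an integer $m > 0$ such that
\begin{equation}
\label{eq:level}
|\tau \circ p - j| \leq m \ \text{ on } Z^{*} \cap \Omega
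\quad \text{for every path connected } Z \subset p^{-1}(F_{j}).
\end{equation}

Let $k > 6m$ be an integer, and let $W$ be a component of $\tau^{-1}([-k,k])$.
Then $W$ is compact, irreducible, and $\pi_{1}$-injective in $Y$.
It is atoroidal since $F$ has no torus components.
Its boundary is the union of the \emph{vertical annuli} $S^{1} \times [-k,k] \subset \partial Y$ and a surface $\partial_{0}W$, which consists of components of $F_{\pm k}$ and tori of $\partial Y$.

The first assertion of the next lemma goes back to Freedman and Freedman~\cite{FF98} and Cooper and Long~\cite{CL99}.
We give a proof that treats disks and annuli together.

\begin{lem}
\label{lem:annuli}
The boundary $\partial W$ is incompressible in $W$.
The boundary curves of any essential map of an annulus to $W$ are homotopic in $\partial W$ into $\partial_{0}W$.
\end{lem}
\begin{proof}
Consider a map $a \colon (A, \partial A) \to (W, \partial W)$.
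For the first assertion, $A$ is a disk and $a|_{\partial A}$ is non-trivial in $\partial W$.
For the second, $A$ is an annulus, $a$ is essential, and we may use the first assertion.
After a homotopy, $\partial A$ contains $n$ disjoint \emph{segments}, each crossing a vertical annulus monotonically, and the rest of $\partial A$ is mapped into $\partial_{0}W$.
We minimize $n$ among all such disks in the first case, and in the homotopy class of $a$ in the second.
Since the components of $\partial_{0}W$ are $\pi_{1}$-injective, it suffices to show that $n = 0$.
Assume that $n > 0$.

Make $a$ transverse to the five surfaces $F_{j}$ with $j \in \{0, \pm 3m, \pm 6m\}$.
Each $a^{-1}(F_{j})$ meets every segment exactly once, and so it contains $n/2$ arcs.
We claim that for each such arc $\beta$, a lift of $a(\beta)$ to $\Omega$ joins two distinct horospheres.

Otherwise $a(\beta)$ is homotopic relative to its endpoints to a path $\beta'$ in a circle $S^{1} \times \{j\}$ of a vertical annulus.
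The homotopy can be taken in $W$ by $\pi_{1}$-injectivity.
Note that the two half-segments on the same side of $\beta$ run to the same end of the vertical annulus.
Together with $\beta'$, they form a path that can be pushed into $\partial_{0}W$.
If $A$ is a disk, we cut it along $\beta$ and replace $a(\beta)$ with $\beta'$.
This gives two disks with fewer segments, and one of them has non-trivial boundary.
If $A$ is an annulus, then $\beta$ is not a spanning arc, and so it cobounds a disk with an arc $\alpha \subset \partial A$.
Since $\partial W$ is incompressible, $a(\alpha)$ is homotopic to $\beta'$ in $\partial W$, and this homotopy decreases $n$.
Both cases contradict the minimality, which proves the claim.

Collapse each segment to a marked point.
We have $5n/2$ arcs in $A$ with disjoint interiors, each joining two distinct marked points.
By an Euler characteristic count, such arcs represent at most $2n$ homotopy classes relative to their endpoints, including the boundary-parallel classes.
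Hence two of the arcs are homotopic.
They end on the same segments, and so they lie over different levels $j \neq j'$, and suitable lifts of their images join the same two horospheres.
The geodesic between the centers of these horospheres contains a point $x \in \Omega$.
By \eqref{eq:level}, $\tau(p(x))$ is within $m$ of both $j$ and $j'$.
This contradicts $|j - j'| \geq 3m$.
\end{proof}

\begin{prop}
\label{prop:bounded}
For each loxodromic $g \in N$, the length $\ell(\rho(g))$ is bounded as $\rho$ ranges over the discrete faithful representations $N \to \mathrm{PSL}(2,\bbC)$.
\end{prop}
\begin{proof}
Represent $g$ by a loop $\kappa$ in $\Int Y$.
Take $k > 6m$ so large that $|\tau| < k - m$ on $\kappa$ and on $\kappa^{*} \cap Y$, and that the component $W$ containing $\kappa$ has non-abelian fundamental group.
By Lemma~\ref{lem:annuli}, Theorem~\ref{thm:window} applies to $W$.
It suffices to show that $\kappa$ is homotopic in $W$ into $W \setminus \Sigma$.

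We first show that $\kappa$ is not homotopic into $\Sigma$.
A thickened torus carries only parabolic elements.
If $\kappa$ is homotopic into an $I$-bundle or a solid torus of $\Sigma$, then a non-zero power of $\kappa$ is homotopic to a boundary curve of an essential map of an annulus.
By Lemma~\ref{lem:annuli}, this power is homotopic into $\partial_{0}W$, and hence into $F_{k}$ or $F_{-k}$.
Then \eqref{eq:level} gives $|\tau| \geq k - m$ on $\kappa^{*} \cap Y$, a contradiction.

It remains to show that $g$ fixes a vertex of the tree dual to the frontier of $\Sigma$.
Let $\tilde{\kappa}$ be a $g$-invariant lift of $\kappa$, parametrized by $\bbR$, and let $\widetilde{W} \subset \Omega$ be the component of $p^{-1}(W)$ containing it.
If $g$ fixes no vertex, it translates along a line in the tree.
Boundary-parallel tori give terminal edges.
Hence there is a lift $\widetilde{A} \subset \widetilde{W}$ of a frontier annulus that separates the two ends of $\tilde{\kappa}$.
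Let $c$ generate the stabilizer of $\widetilde{A}$.
By the previous paragraph, no non-zero power of $g$ lies in $\langle c \rangle$, and so $g$ and $c$ have no common fixed point.
Thus $\tilde{\kappa}$ projects to a proper line $\lambda$ in $V = \bbH^{3}/\langle c \rangle$.
Its algebraic intersection number with the compact annulus $\widetilde{A}/\langle c \rangle$ is $\pm 1$.

We claim that the two boundary curves of this annulus are homotopic in $V \setminus \lambda$.
By Lemma~\ref{lem:annuli}, the two boundary lines of $\widetilde{A}$ are $c$-equivariantly homotopic in $\partial\widetilde{W}$ to lines $l_{1}$ and $l_{2}$ over $\partial_{0}W$.
These homotopies miss $\tilde{\kappa}$.
Let $C_{i}$ be the closed convex hull of $l_{i}$.
If $l_{i}$ lies over $F_{\pm k}$, then $C_{i}$ misses $\tilde{\kappa}$ by \eqref{eq:level}.
If it lies over a torus of $\partial Y$, then $C_{i}$ lies in a horoball and again misses $\tilde{\kappa}$.
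Let $E$ be the axis of $c$ if $c$ is loxodromic, and the chosen horoball at its fixed point if $c$ is parabolic.
In the first case, each $C_{i}$ contains $E$.
In the second, each $C_{i}$ contains a ray to the fixed point.
Thus $E$ meets both $C_{i}$ and misses $\tilde{\kappa}$.
The sets $C_{1}$, $E$, and $C_{2}$ are convex and $c$-invariant.
Successive geodesic homotopies in these three sets carry $l_{1}$ equivariantly to $l_{2}$, which proves the claim.

The annulus and this homotopy form a singular torus in $V$ whose algebraic intersection number with $\lambda$ is $\pm 1$.
This is impossible since $H_{2}(V, \bbZ) = 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cyclic}]
For $\varphi \in \Aut(N)$ and $\gamma \in \Gamma$, the maps $\varphi^{\pm 1} \circ c_{\gamma}$ are discrete faithful representations of $N$.
Hence $\varphi$ is geometric by Propositions~\ref{prop:bounded} and \ref{prop:criterion}.

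For the second assertion, identify the kernel in $\Gamma' = \pi_{1}(M')$ with $N$.
The conjugation action on $N$ gives a homomorphism $\rho \colon \Gamma' \to \Lambda$ that is the identity on $N$.
Its kernel $C$ centralizes $N$ and meets it trivially.
If $C$ were non-trivial, $N \times C$ would have finite index in $\Gamma'$, and its quotient $N$ would be finitely generated.
Hence $\rho$ is injective.
The group $\Lambda/N$ is virtually $\bbZ$, and so its infinite subgroup $\rho(\Gamma')/N$ has finite index.
By Lemma~\ref{lem:holonomy}, $M'$ is hyperbolic with holonomy $\rho$.
The group $\Gamma \cap \rho(\Gamma')$ contains $N$ and has finite index in both lattices, and so it gives a common finite cyclic cover.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:knot}]
By Theorem~\ref{thm:cyclic}, $K'$ is hyperbolic, and the two exteriors have a common finite cyclic cover.
After replacing $K'$ with its mirror image if necessary, we may assume that both covering maps preserve the orientation.
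Boileau, Boyer, Cebanu, and Walsh \cite[Theorem 1.7(1)]{BBCW12} proved that a hyperbolic knot that shares such a cover with an inequivalent hyperbolic knot is fibered.
Since $K$ is not fibered, $K'$ is isotopic to $K$.
\end{proof}

\end{document}
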